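# Every unitary braided category is the Connes invariant of a II₁ factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every unitary braided tensor category with countably many simple objects is the categorical Connes invariant $\tilde\chi(M)$ of a separable McDuff II₁ factor. The same construction shows that every unitary braided fusion category, completed under direct sums, is the Drinfeld center of a bicommutant category. We also prove that the invariants of commensurable II₁ factors have a common condensation. Hence two unitary modular categories come from commensurable factors exactly when they are Witt equivalent.

## 1. Introduction

Ferrer [F] proved a Gelfand–Naimark theorem for operator algebraic tricategories by means of the Yoneda embedding. This leaves open which higher operator categories actually occur as invariants of operator algebras. We address the question for braided categories, which are the tricategories with one object and one 1-morphism, and for the invariant $\tilde\chi$ that motivates [F].

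A *unitary braided tensor category* (UBTC) is a rigid C\*-tensor category with simple unit, direct sums, subobjects and a unitary braiding. Connes [C] introduced the group $\chi(M)$ of a II₁ factor, and Jones [J] defined a quadratic form $\kappa$ on it. Popa [P1] enlarged $\chi(M)$ to the category $\tilde\chi(M)$ of approximately inner, centrally trivial bimodules. Chen, Jones and Penneys [CJP] proved that $\tilde\chi(M)$ is a UBTC.

The best previous realization results are the following.

- The Drinfeld center of any unitary fusion category occurs as $\tilde\chi(M)$ [CJP].
- $\mathrm{Rep}(G)$ occurs for every finite group $G$. This 2026 theorem of Chen [Ch] gave the first non-modular fusion examples.

To my knowledge, no modular category other than a Drinfeld center was known to occur. This includes the semion, Ising and Fibonacci categories.

**Theorem A.** *For every UBTC $\mathcal B$ with countably many isomorphism classes of simple objects, there is a separable McDuff II₁ factor $M$ with $\tilde\chi(M)\simeq\mathcal B$ as unitary braided tensor categories.*

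Henriques [H1] proposed bicommutant categories as the values of Reshetikhin–Turaev theories on a point. The basic requirement is that the Drinfeld center be the given modular category. This was achieved for centers of unitary fusion categories [HP] and for representation categories of finite-index conformal nets [H2]. For a general unitary modular category, the second route depends on the open problem of reconstructing a conformal net. Realizations in other frameworks appear in [KZ, FST, FLPS]. Write $\mathrm{Hilb}(\mathcal B)$ for the completion of $\mathcal B$ under countable orthogonal sums.

**Theorem B.** *For every unitary braided fusion category $\mathcal B$, there is a bicommutant category $\mathcal L$ with $Z(\mathcal L)\simeq\mathrm{Hilb}(\mathcal B)$ as braided W\*-tensor categories. It is a full subcategory of the bimodules over the hyperfinite II₁ factor.*

We use the definitions of [HP, H2], recalled in §6. We make no claim about full dualizability of $\mathcal L$.

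Write $\mathcal C\rightsquigarrow\mathcal D$ ("$\mathcal C$ condenses to $\mathcal D$") if $\mathcal D$ is equivalent to the category $\mathcal C^{\rm loc}_\Theta$ of local modules over a connected commutative Q-system $\Theta\in\mathcal C$. This relation is transitive [FFRS, §4]. Two II₁ factors are *commensurable* if there is a nonzero bifinite bimodule between them. The behavior of $\tilde\chi$ under finite-index extension was known for commutative Q-systems in $\tilde\chi$ [CJP] and for certain finite group actions [Ch]. We treat arbitrary finite index.

**Theorem C.** *If $N$ and $M$ are commensurable separable II₁ factors, then $\tilde\chi(N)$ and $\tilde\chi(M)$ condense to a common UBTC.*

**Corollary D.**

1. *Every countable abelian group with a $\mathbb T$-valued quadratic form occurs as $(\chi(M),\kappa)$.*
2. *Unitary modular categories $\mathcal B_1,\mathcal B_2$ are the invariants of a pair of commensurable II₁ factors if and only if they are unitarily Witt equivalent, meaning that $\mathcal B_1\boxtimes\mathcal B_2^{\rm rev}$ is the center of a unitary fusion category.*
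3. *If $\tilde\chi(M)$ is modular with non-real Gauss sum, then $M$ is not commensurable with $M^{\rm op}$.*

**Method and credit.** We place a copy of a von Neumann algebra object of $\mathcal B$ at each site $1,2,3,\dots$ and take the neutral part of their braided tensor product. Cutting this chain once gives a Longo–Rehren inclusion [LR], which sees all of $Z(\mathcal B)$. Only $\mathcal B$ is compatible with all cuts at once (Theorem 4.2). Sites with spectral gap give Theorem A, and hyperfinite sites give Theorem B.

The use of spectral gap follows Popa [P2], and the localization picture is that of Doplicher–Haag–Roberts. Our first site is a version of the construction in [GJS, JSW]. Lemma 6.3 adapts the absorbing objects of [HP, H2].

## 2. Conventions

All Hilbert spaces and preduals are separable. For a II₁ factor $(M,\tau)$, $\mathrm{Bim}(M)$ is the category of Hilbert bimodules under Connes fusion $\boxtimes$. Right-bounded vectors have an $M$-valued inner product $\langle\xi|\eta\rangle$.

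For a von Neumann subalgebra $S\subset M$, let $H^S$ be the space of $S$-central vectors of $H$. The usual convexity argument gives
$$\operatorname{dist}(\xi,H^S)\le\sup_{v\in U(S)}\|[v,\xi]\|.\tag{2.1}$$
Call $H$ *$S$-trivial* if $H^SM$ spans a dense subspace.

**Lemma 2.1.** *$H$ is $S$-trivial if and only if it embeds in $\ell^2\otimes L^2M$ as an $S$–$M$ bimodule. Hence $S$-triviality passes to countable sums, summands and fusion products. The right-bounded vectors of $H^S$ are dense in $H^S$, and their inner products lie in $S'\cap M$.*

*Proof.* For $\xi\in H^S$ we have $\langle\xi,\xi m\rangle=\tau(hm)$ with $h\in L^1(S'\cap M)_+$. So $\xi m\mapsto h^{1/2}m$ is an $S$–$M$ isometry, and a maximality argument gives the embedding. Conversely, projections of central vectors are central. Cutting $\xi$ by spectral projections of $h$ gives bounded central approximations. ∎

We identify a bifinite bimodule $X$ with its bounded vectors. Left and right boundedness agree, with equivalent norms, and fusion is the algebraic tensor product. A *basis* is a finite family with $\sum_i b_i\langle b_i|x\rangle=x$ for all $x$.

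Fix a free ultrafilter $\omega$. Let $X^\omega=X\otimes_MM^\omega$ be the ultrapower of uniformly bounded sequences, and let $X_\omega$ be its $M$-central part. Thus $M_\omega=M'\cap M^\omega$. By separability, the definitions of [CJP] read as follows (see also [Ch, §2.3]).

- $X$ is *approximately inner* (ai) if $X^\omega$ has a basis contained in $X_\omega$.
- $X$ is *centrally trivial* (ct) if every $x\in X$ commutes with $M_\omega$.

The category $\tilde\chi(M)$ consists of the bifinite $X$ such that $X$ and $\bar X$ are ai and ct. We use three results of [CJP].

**(F1)** Both properties pass to finite sums, summands and fusion products. For $X$ ai and $Y$ ct there is a unique unitary bimodule map $u_{X,Y}:X\boxtimes Y\to Y\boxtimes X$ with
$$u_{X,Y}(b\otimes y)=y\otimes b\qquad(b\in X_\omega,\ y\in Y).\tag{2.2}$$
It is natural and multiplicative in each variable, and it gives the braiding of $\tilde\chi(M)$. Equation (2.2) restates the formula $u_{X,Y}=\sum_{i,j}|y_j\otimes b_i\rangle\langle b_i\otimes y_j|$ for bases $b_i\in X_\omega$ and $y_j\in Y$.

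**(F2)** $\tilde\chi$ is invariant under stable isomorphism.

**(F3)** If $N\subset M$ has finite index and $\Theta={}_NM_N$ is a commutative Q-system in $\tilde\chi(N)$, then $\tilde\chi(M)\simeq\tilde\chi(N)^{\rm loc}_\Theta$.

## 3. Field systems

Fix a strict UBTC $\mathcal B$ with braiding $\beta$ and a countable set $\mathrm{Irr}$ of representatives of its simple objects. The tensor product and braiding extend to $\mathrm{Hilb}(\mathcal B)$; see [NY] for this completion. Let $R_X:\mathbb 1\to\bar X\otimes X$ and $\bar R_X:\mathbb 1\to X\otimes\bar X$ be standard solutions of the conjugate equations. Let $\operatorname{Tr}$ and $d$ be the resulting spherical trace and dimension. We suppress the canonical unitaries $\overline{X\otimes Y}\cong\bar Y\otimes\bar X$ and $\bar{\bar X}\cong X$.

A *field of charge* $X\in\mathcal B$ on $\mathcal H\in\mathrm{Hilb}(\mathcal B)$ is a morphism $\xi:\mathcal H\to\mathcal H\otimes X$. For $\eta$ of charge $Y$ and $f:X\to X'$, put
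$$f\cdot\xi=(1\otimes f)\xi,\qquad \xi\star\eta=(\xi\otimes1_Y)\eta,\qquad \bar\xi=(\xi^*\otimes1_{\bar X})(1\otimes\bar R_X).$$
The product $\star$ is associative. The conjugate equations give
$$\overline{\xi\star\eta}=\bar\eta\star\bar\xi,\qquad \overline{f\cdot\xi}=\bar f\cdot\bar\xi,\qquad \bar{\bar\xi}=\xi,\qquad \xi^*\xi'=R_X^*\cdot(\bar\xi\star\xi').$$

A *field system* $A$ consists of an object $\mathcal H$, an isometry $\Omega:\mathbb 1\to\mathcal H$, and linear spaces $A(X)$ of fields of charge $X$, such that:

- the spaces are closed under the three operations, and $1\in A(\mathbb 1)$;
- $A(X)\Omega$ is dense in the Hilbert space $L^2A(X):=\operatorname{Hom}(\mathbb 1,\mathcal H\otimes X)$;
- $\|\bar\xi\Omega\|=\|\xi\Omega\|$ for all $\xi\in A(X)$.

The operations are separately $\sigma$-strong\* continuous, so the closures of the $A(X)$ again form a field system. We pass to these closures unless we say "algebraic".

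We have $\|(\xi\star\eta)\Omega\|=\|(\bar\eta\star\bar\xi)\Omega\|\le\|\bar\eta\|\,\|\xi\Omega\|$. By the density axiom, $\xi\Omega=0$ therefore implies $\xi=0$. So $N=A(\mathbb 1)$ is a von Neumann algebra with faithful normal trace $\tau(a)=\Omega^*a\Omega$. The product $\star$ makes $A(X)$ an $N$-bimodule with inner product $\langle\xi|\xi'\rangle=\xi^*\xi'$ and completion $L^2A(X)$.

Call $A$ *outer* if $N$ is infinite-dimensional, $A(X)\neq0$ for $X\ne0$, and
$$L^2A(X)^N=\Omega\otimes\operatorname{Hom}(\mathbb 1,X)\quad\text{for all }X.$$
Taking $X=\mathbb 1$ shows that $N$ is then a II₁ factor.

**Lemma 3.1.** *If $A$ is outer, each $A(X)$ contains a finite family with $\sum_i b_ib_i^*=1_{\mathcal H\otimes X}$. The assignment $X\mapsto A(X)$, with tensorator $\star$, is a fully faithful unitary tensor functor into bifinite $N$-bimodules. The left and right dimensions of $A(X)$ equal $d(X)$.*

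*Proof.* Let $A(X,Y)\subset\operatorname{Hom}(\mathcal H\otimes X,\mathcal H\otimes Y)$ correspond to $A(Y\otimes\bar X)$ under Frobenius reciprocity. Composition corresponds to $\star$ followed by a contraction, and adjoints correspond to conjugates. So these spaces form a W\*-category. The third axiom says that
$$T\mapsto\operatorname{Tr}\big((\Omega^*\otimes1)T(\Omega\otimes1)\big)$$
is a trace on it, and this trace is faithful. By outerness, the elements of $A(X,Y)$ commuting with $N$ are exactly $1\otimes\operatorname{Hom}(X,Y)$.

Let $X\not\cong\mathbb 1$ be simple and put $Z=\mathbb 1\oplus X$. The center of $A(Z,Z)$ lies in $\operatorname{End}(Z)=\mathbb C^2$, and it is trivial because $A(X)\ne0$. Comparison of projections in this finite factor gives the $b_i$. Direct sums handle general $X$.

The $b_i$ form a basis, and $\sum\tau(b_i^*b_i)=d(X)$. A right module map $t:A(X)\to A(Y)$ is composition with $\sum t(b_i)b_i^*\in A(X,Y)$. This gives full faithfulness. The product $\star$ is isometric on $A(X)\otimes_NA(Y)$, and it is onto because products of bases are bases. Finally, $\xi\mapsto\bar\xi$ identifies the conjugate bimodule with $A(\bar X)$. ∎

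### A site with spectral gap

**Lemma 3.2.** *There is an outer field system $A$ with elements $x_1,\dots,x_9\in A(\mathbb 1)$ such that, for all $X$ and all $\zeta\in L^2A(X)$,*
$$\operatorname{dist}\big(\zeta,\Omega\otimes\operatorname{Hom}(\mathbb 1,X)\big)^2\le\sum_j\|[x_j,\zeta]\|^2.\tag{3.1}$$

*Proof.* Take an alphabet with involution as follows. It has self-conjugate letters $j=1,\dots,9$, with $X_j=\mathbb 1$. For each $X\in\mathrm{Irr}$ it has a pair of letters $s,\bar s$, with $X_s=X$ and $X_{\bar s}=\bar X$. For a word $w=s_1\cdots s_k$, put $X_w=X_{s_1}\otimes\dots\otimes X_{s_k}$ and $\bar w=\bar s_k\cdots\bar s_1$.

Let $\mathcal H=\bigoplus_wX_w$, with $\Omega$ given by the empty word. Let $\ell_s:\mathcal H\otimes X_s\to\mathcal H$ be the isometry appending $s$. Put $a_s^-=\ell_s^*$ and $a_s^+=\overline{a^-_{\bar s}}$, and define
$$W(w)=\sum_{i=0}^k a^+_{s_1}\star\dots\star a^+_{s_i}\star a^-_{s_{i+1}}\star\dots\star a^-_{s_k}.$$
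Since $a_s^-\star a_t^+=\delta_{s,\bar t}\,R_{X_t}\cdot1$, we get
$$W(s)\star W(tw)=W(stw)+\delta_{s,\bar t}\,(R_{X_t}\otimes1)\cdot W(w).$$
Also $\overline{W(w)}=W(\bar w)$ and $W(w)\Omega=R_{X_w}$. So the span of the fields $f\cdot W(w)$ is closed under the three operations. Applying these fields to $\Omega$ identifies
$$L^2A(X)=\bigoplus_w\operatorname{Hom}(X_w,X),\qquad\langle f,g\rangle=\operatorname{Tr}(f^*g).$$
Conjugation becomes $f\mapsto\bar f$, which is isometric. Thus $A$ is a field system.

Put $x_j=W(j)$. It acts on the left by $\lambda_j+\lambda_j^*$ and on the right by $\rho_j+\rho_j^*$, where the isometries $\lambda_j,\rho_j$ prefix and suffix the letter $j$. We have $\sum\lambda_j\lambda_j^*\le1$ and $\sum\rho_j\rho_j^*\le1$. If $\zeta$ is orthogonal to the empty word, then $\lambda_j^*\rho_j\zeta=\rho_j\lambda_j^*\zeta$. Hence
$$\sum_j\|(\lambda_j-\rho_j)\zeta\|^2=18\|\zeta\|^2-2\operatorname{Re}\sum_j\langle\rho_j^*\zeta,\lambda_j^*\zeta\rangle\ge16\|\zeta\|^2,$$
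while $\sum_j\|(\lambda_j^*-\rho_j^*)\zeta\|^2\le4\|\zeta\|^2$. The triangle inequality gives (3.1), and outerness follows. ∎

### A hyperfinite site

**Lemma 3.3.** *If $\mathcal B$ is fusion, there is an outer field system that is the closure of an increasing union of finite-dimensional spaces $A^k(X)$. Each family $A^k$ is closed under the three operations, and $A^1(X)$ contains a basis.*

*Proof.* Let $V=\mathbb 1\oplus\bigoplus_{X\in\mathrm{Irr}}X$ and $A^k(X)=\operatorname{Hom}(V^{\otimes k},V^{\otimes k}\otimes X)$, with inclusions $\xi\mapsto1_V\otimes\xi$. Let $\mathcal H$ be the inductive limit of $\bar V^{\otimes k}\otimes V^{\otimes k}$ along insertion of $d(V)^{-1/2}R_V$ in the middle. The term $k=0$ gives $\Omega$, and $\xi$ acts as $1\otimes\xi$.

Frobenius reciprocity gives density, and $\|\xi\Omega\|^2=d(V)^{-k}\operatorname{Tr}(\xi^*\xi)=\|\bar\xi\Omega\|^2$. Since $V$ contains every simple object, $A^1(X)$ contains a basis. The Bratteli diagram of $N=A(\mathbb 1)$ is stationary with strictly positive matrix, and $d(V)>1$. So $N$ is a II₁ factor.

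For outerness we argue as in [W]. Let $X\not\cong\mathbb 1$ be simple and let $\zeta\in L^2A(X)$ be central. Its projection $\zeta_k\in A^k(X)$ commutes with $A^k(\mathbb 1)$. Let $z_k$ project onto the $\mathbb 1$-isotypic part of $V^{\otimes k}$. Then $\zeta_kz_k=(z_k\otimes1)\zeta_kz_k=0$, because $\operatorname{Hom}(\mathbb 1,X)=0$. By uniqueness of the trace,
$$\tau(z_k)\|\zeta\|^2=\|\zeta z_k\|^2\le\|\zeta-\zeta_k\|^2\to0.$$
The multiplicity of $\mathbb 1$ in $V^{\otimes k}$ is at least the number of simple summands of $V^{\otimes(k-1)}$. So $\tau(z_k)\ge d(V)^{-2}$, and $\zeta=0$. ∎

## 4. The half-infinite braided product

Let $c_{X,Y}=\beta_{Y,X}^{-1}$ be the reverse braiding. Given field systems $A,A'$ on $\mathcal H,\mathcal H'$ and fields $\xi\in A(X)$, $\eta\in A'(Y)$, define fields on $\mathcal H\otimes\mathcal H'$ by
$$\xi^{(1)}=(1\otimes c_{X,\mathcal H'})(\xi\otimes1),\qquad\eta^{(2)}=1\otimes\eta.$$
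Naturality, unitarity and the hexagon identities show that both maps preserve the three operations. Both $\eta^{(2)}\star\xi^{(1)}$ and $c_{X,Y}\cdot(\xi^{(1)}\star\eta^{(2)})$ equal $(1\otimes c_{X,\mathcal H'\otimes Y})(\xi\otimes\eta)$. Thus
$$\beta_{Y,X}\cdot(\eta^{(2)}\star\xi^{(1)})=\xi^{(1)}\star\eta^{(2)}.\tag{4.1}$$
In particular, fields of charge $\mathbb 1$ in either system commute with all fields of the other.

**Lemma 4.1.** *The fields $f\cdot(\xi^{(1)}\star\eta^{(2)})$ span a field system $A\odot A'$ with vacuum $\Omega\otimes\Omega'$, and*
$$L^2(A\odot A')(Z)\cong\bigoplus_{X,Y\in\mathrm{Irr}}L^2A(X)\otimes L^2A'(Y)\otimes\operatorname{Hom}(X\otimes Y,Z).\tag{4.2}$$
*Both actions of $A(\mathbb 1)$ are on the first factor, and both actions of $A'(\mathbb 1)$ are on the second. If $A$ is outer, the $A(\mathbb 1)$-central vectors form $L^2A'(Z)$, and symmetrically. So a product of outer systems is outer.*

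*Proof.* Closure under the operations follows from (4.1). We may take $X,Y\in\mathrm{Irr}$. Write $\xi\Omega=(p\otimes1)R_X$ and $\eta\Omega'=(q\otimes1)R_Y$, with $p:\bar X\to\mathcal H$ and $q:\bar Y\to\mathcal H'$. Naturality gives
$$\big(f\cdot(\xi^{(1)}\star\eta^{(2)})\big)(\Omega\otimes\Omega')=\big((p\otimes q)c_{\bar X,\bar Y}^{-1}\otimes f\big)R_{X\otimes Y}.$$
These vectors are total. They are orthogonal for different pairs $(X,Y)$. For a fixed pair, their inner products are
$$\langle\xi_1\Omega,\xi_2\Omega\rangle\,\langle\eta_1\Omega',\eta_2\Omega'\rangle\,\frac{\operatorname{Tr}(f_1^*f_2)}{d(X)d(Y)}.$$
This proves (4.2). By (4.1), conjugation sends $\xi\otimes\eta\otimes f$ to $\bar\xi\otimes\bar\eta\otimes\bar fc_{\bar X,\bar Y}$, so it is isometric. The description of the actions also follows from (4.1), and it implies the remaining claims. ∎

Now fix an outer system $A$. For an interval $I\subset\mathbb N=\{1,2,\dots\}$, let $\mathcal H_I=\bigotimes_{i\in I}\mathcal H$. For infinite $I$ this means the inductive limit along $1\otimes\Omega$. Let $\xi^{(i)}$ denote $\xi$ acting at site $i$, with its charge moved past all later sites by $c$. Let $A_I$ be generated by these fields.

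For finite $I$, $A_I$ is an outer field system by Lemma 4.1. For infinite $I$, the axioms pass to the increasing union. Outerness does too, since the projection of a central vector onto $L^2A_{I\cap[1,n]}(X)$ is central there.

For adjacent intervals $I<J$ we have $A_{I\cup J}=A_I\odot A_J$. We regard every $A_I$ as a subsystem of $A_{\mathbb N}$. For $n\ge1$ put
$$M=A_{\mathbb N}(\mathbb 1),\qquad P_n=A_{[1,n]}(\mathbb 1),\qquad T_n=A_{(n,\infty)}(\mathbb 1),$$
$$F(X)=L^2A_{\mathbb N}(X),\qquad F_n(X)=L^2A_{[1,n]}(X).$$
Lemmas 3.1 and 4.1 give the following properties.

- **(P1)** $M,P_n,T_n$ are II₁ factors, and $\bigcup P_n$ is dense in $M$. We have $P_n'\cap M=T_n$ and $T_n'\cap M=P_n$.
- **(P2)** $F$ and $F_n$ are fully faithful unitary tensor functors. As a $P_n$-bimodule, $L^2M$ is a direct sum of copies of the $F_n(X)$.
- **(P3)** For $m>n$, the $A_{(n,m]}(\mathbb 1)$-central vectors of $F_m(X)$ form $F_n(X)$.
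- **(P4)** A basis $(b_j)$ of $A(X)$ gives a basis $(b_j^{(i)})$ of $F(X)$ at each site $i$.

Define full subcategories of $\mathrm{Bim}(M)$ by
$$\mathcal L=\Big\{K:\ \bigcup_nK^{T_n}\text{ is dense in }K\Big\},\qquad\mathcal R=\{H:\ H\text{ is }P_n\text{-trivial for every }n\}.$$

**Theorem 4.2.** *$\mathcal L\cap\mathcal R$ consists exactly of the countable direct sums of the $F(X)$.*

*Proof.* These sums lie in both categories by (P4).

Conversely, let $K\in\mathcal L\cap\mathcal R$ and $\xi\in K^{T_n}$. For $m>n$, Lemma 2.1 and (P2) give a $P_m$-bimodular isometry
$$K\to\bigoplus_{X\in\mathrm{Irr}}F_m(X)\otimes\ell^2\ \subset\ \mathcal F:=\bigoplus_{X\in\mathrm{Irr}}F(X)\otimes\ell^2.$$
By (P3), the image $\xi_m$ of $\xi$ lies in $\bigoplus_XF_n(X)\otimes\ell^2$. It therefore defines a normal functional $\varphi_m$ on $\prod_XB(F_n(X))$.

The $F_n(X)$ are irreducible and pairwise inequivalent. So this product algebra is generated by the two actions of $P_n$. For $a,b\in P_m$, and in particular for $a,b\in P_n$, we have $\langle\xi_m,a\xi_mb\rangle=\langle\xi,a\xi b\rangle$. Hence $\varphi_m$ does not depend on $m$.

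By compression to $\bigoplus_XF_n(X)$, the functional $\varphi_m$ determines $\langle\xi_m,a\xi_mb\rangle$ for all $a,b\in M$. It follows that
$$\langle\xi,a\xi b\rangle=\langle\xi_{n+1},a\xi_{n+1}b\rangle$$
for $a,b\in\bigcup_mP_m$, and then for $a,b\in M$ by normality. Thus $\overline{M\xi M}$ embeds in $\mathcal F$. These sub-bimodules span $K$, so $K$ is a direct sum of copies of the irreducible $F(X)$. ∎

## 5. Proof of Theorem A

Use the site of Lemma 3.2. Any bounded sequence $a_n\in T_n$ is central. So $M$ has noncommuting central sequences and is McDuff.

**Spectral gap.** Let $p_i$ project $L^2M$ onto its $A_{\{i\}}(\mathbb 1)$-central vectors. These projections commute, because the algebras do. By Lemma 4.1, $p_1\cdots p_n$ projects onto $L^2T_n$.

By (4.2), $L^2M$ is a sum of copies of the $L^2A(X)$ as a bimodule over any one site. So (3.1) applies at each site. Put $G_n=\{x_j^{(i)}:i\le n,\ j\le9\}$. Since $1-p_1\cdots p_n\le\sum_i(1-p_i)$, we get
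$$\|x-E_{T_n}(x)\|_2^2\le\sum_{a\in G_n}\|[a,x]\|_2^2\qquad(x\in M).\tag{5.1}$$

**$F$ is a braided functor into $\tilde\chi(M)$.** The sequences $(b_j^{(n)})_n$ form a basis in $F(X)_\omega$, so $F(X)$ is ai. By (5.1), $M_\omega\subset T_1^\omega$, and this algebra commutes with the basis $(b_j^{(1)})$. So $F(X)$ is ct. The same holds for the conjugate $F(\bar X)$.

Comparing (2.2) with (4.1) on products of these bases gives $u_{F(Y),F(X)}=F(\beta_{Y,X})$.

**Every ct bimodule $K$ lies in $\mathcal L$.** For bounded $\xi\in K$, the numbers $\sup_{v\in U(T_n)}\|[v,\xi]\|$ decrease to $0$. Otherwise we would obtain a central sequence not commuting with $\xi$. Now apply (2.1).

**Every ai bimodule $K$ lies in $\mathcal R$.** Let $b_i=(b_i^k)_k\in K_\omega$ be a basis, and fix $n$. By (5.1),
$$\sup_{v\in U(P_n)}\|[v,x]\|_2^2\le4\sum_{a\in G_n}\|[a,x]\|_2^2$$
for $x\in M$, and hence for $x\in M^\omega$. The map $\eta\mapsto(\langle b_i|\eta\rangle)_i$ is an $M$-bimodular isometry from $K$ into a finite multiple of $L^2(M^\omega)$. So the same inequality holds for vectors of $K$.

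Applying it to $b_i^k$ and using (2.1) gives $\lim_{k\to\omega}\operatorname{dist}(b_i^k,K^{P_n})=0$. Every bounded $\eta$ equals $\lim_{k\to\omega}\sum_ib_i^k\langle b_i^k|\eta\rangle$, with coefficients bounded in operator norm. So $\eta$ lies in the closed span of $K^{P_n}M$.

By Theorem 4.2, every object of $\tilde\chi(M)$ is a direct sum of $F(X)$'s. The sum is finite by bifiniteness. Thus $F:\mathcal B\to\tilde\chi(M)$ is a unitary braided equivalence. ∎

## 6. Proof of Theorem B

Let $M$ be a hyperfinite factor, and let $\mathcal T\to\mathrm{Bim}(M)$ be a tensor functor compatible with adjoints and conjugation. The *commutant* $\mathcal T'$ consists of bimodules $K$ with a *half-braiding*. This is a family of unitaries $e_H:K\boxtimes H\to H\boxtimes K$, natural in $H\in\mathcal T$, with
$$e_{H_1\boxtimes H_2}=(1\boxtimes e_{H_2})(e_{H_1}\boxtimes1).$$
The category $\mathcal T$ is a *bicommutant category* if the canonical functor $\mathcal T\to\mathcal T''$ is an equivalence. For a full subcategory $\mathcal T$, the center $Z(\mathcal T)$ is the part of $\mathcal T'$ with $K\in\mathcal T$ [HP, H2].

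Let $\mathcal B$ be fusion and use the site of Lemma 3.3. Then $M$ is hyperfinite. We show that $\mathcal L'=\mathcal R$ and $\mathcal R'=\mathcal L$.

**Lemma 6.1.** *Let $I$ be $[1,n]$ or $(n,\infty)$, and let $S=A_I(\mathbb 1)$. For $H\in\mathrm{Bim}(M)$, let $H_S$ be the closed span of $H^SM$. Then $H_S$ contains the range of every $S$-bimodular linear map $t:A_I(X)\to H$. Moreover, $H_S$ is the sub-bimodule generated by $H^S$.*

*Proof.* Let $J$ be the complement of $I$, and let $(b_i)$ be a basis of $A_I(X)$. The formula $\xi\mapsto\sum t(b_i)\langle b_i|\xi\rangle$ extends $t$ to an $S$–$M$ bimodular map on $A_{\mathbb N}(X)$. This module has an $S$-central basis in $A_J(X)$, which proves the first claim.

Apply it to $t(\eta)=\langle\gamma|\eta\rangle\xi$, for $\gamma\in A_J(X)$ and $\xi\in H^S$. By Lemma 4.1 and (4.1), the elements $\langle\gamma|\eta\rangle$ span a dense \*-subalgebra of $M$. Hence $MH^S\subset H_S$. ∎

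For these $S$, being $S$-trivial thus means being generated by $H^S$ as a bimodule. This property passes to conjugates. Also, $\mathcal L$ consists of the direct sums of $T_n$-trivial bimodules, with $n$ varying. By Lemma 2.1, both $\mathcal L$ and $\mathcal R$ are closed under countable sums, summands, fusion and conjugation.

**The canonical half-braiding.** Let $H\in\mathcal R$, let $K$ be $T_n$-trivial, and let $m\ge n$. Take right-bounded $\eta,\eta'\in H^{P_m}$ and $\xi,\xi'\in K^{T_m}$. Then $\langle\eta|\eta'\rangle\in T_m$ and $\langle\xi|\xi'\rangle\in P_m$, so
$$\langle\eta\otimes\xi|\eta'\otimes\xi'\rangle=\langle\xi|\xi'\rangle\langle\eta|\eta'\rangle=\langle\xi\otimes\eta|\xi'\otimes\eta'\rangle.$$
Hence $\eta\otimes\xi\mapsto\xi\otimes\eta$ extends to a $P_m$–$M$ bimodular unitary $\sigma_{H,K}:H\boxtimes K\to K\boxtimes H$.

The vectors with $\eta\in H^{P_m}$ and $\xi\in K^{T_n}$ already generate the right module. So $\sigma_{H,K}$ is independent of $m$, and therefore $M$-bimodular. Extend it to all $K\in\mathcal L$ by direct sums. Its defining formula shows that it is natural and multiplicative in both variables. By (4.1), $\sigma_{F(Y),F(X)}=F(\beta_{Y,X})$.

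We must show that there are no other half-braidings. For a von Neumann subalgebra $S\subset M$, put $\Gamma_S=L^2M\boxtimes_SL^2M$. It is generated by the $S$-central vector $1\otimes1$. In particular $\Gamma_{T_n}\in\mathcal L$.

**Lemma 6.2.** *(a) A bimodule with a half-braiding over $\mathcal L$ lies in $\mathcal R$. (b) A bimodule with a half-braiding over $\mathcal R$ lies in $\mathcal L$.*

*Proof.* (a) At $\Gamma_{T_n}$, a half-braiding of $H$ is a unitary
$$H\boxtimes_{T_n}L^2M\to L^2M\boxtimes_{T_n}H.$$
Right multiplication by $P_n$ on the first factor of $\Gamma_{T_n}$ consists of bimodule endomorphisms. By naturality and left linearity, the unitary intertwines both $P_n$-actions on the first factors.

For these actions, the left side contains $H$, and the right side embeds in a multiple of $L^2M$. By (P2), $H$ is a sum of $F_n(X)$'s as a $P_n$-bimodule. By Lemma 6.1 it is $P_n$-trivial.

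(b) Suppose $K\notin\mathcal L$. By (2.1) and Kaplansky density, there are $\xi\in K$, $\delta>0$, finite intervals $I_1<I_2<\cdots$ and unitaries $v_k\in A_{I_k}(\mathbb 1)$ with $\|[v_k,\xi]\|>\delta$. The $v_k$ commute with each other.

Give $\Xi=\{0,1\}^{\mathbb N}$ the uniform product measure. For $x\in\Xi$, let $\theta_x=\prod_k\operatorname{Ad}v_k^{x_k}\in\operatorname{Aut}(M)$. On each $P_n$ this product is finite. Therefore
$$H=L^2(\Xi;L^2M),\qquad(afb)(x)=\theta_x(a)f(x)b,$$
lies in $\mathcal R$. Identify both $H\boxtimes K$ and $K\boxtimes H$ with $L^2(\Xi;K)$. The actions are $\theta_x(a)f(x)b$ and $af(x)\theta_x^{-1}(b)$, respectively.

Let $\mathsf S_k$ flip the $k$-th coordinate of $\Xi$. Let $\mathsf L_k,\mathsf R_k$ be pointwise left and right multiplication by $v_k^{2x_k-1}$. Then $\mathsf L_k\mathsf S_k$ is a bimodule endomorphism of $H$. It induces $\mathsf L_k\mathsf S_k$ on $H\boxtimes K$ and $\mathsf R_k\mathsf S_k$ on $K\boxtimes H$.

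Suppose $K$ has a half-braiding, and put $e=e_H$. By naturality, $e$ commutes with $L^\infty(\Xi)$, and $e\mathsf R_k\mathsf S_k=\mathsf L_k\mathsf S_ke$. Since $\theta_x(v_k)=v_k$, bimodularity shows that $e$ also commutes with $\mathsf R_k$. Thus
$$\mathsf R_k^*\mathsf L_k=e\mathsf S_ke^*\mathsf S_k.$$
The right side tends strongly to $1$, because $\mathsf S_k$ does. On the constant function $\xi$, this contradicts $\|[v_k,\xi]\|>\delta$. ∎

**Lemma 6.3.** *Let $\mathcal T$ be $\mathcal L$ or $\mathcal R$. Suppose that $S=(S'\cap M)'\cap M$, that $\Gamma_S\in\mathcal T$, and that $H\in\mathcal T$ is $S$-trivial. Then any two half-braidings $e,e'$ over $\mathcal T$ on a bimodule $K$ agree at $H$.*

*Proof.* Put $\Gamma=\Gamma_S$, and put $\phi_L=e_L^*e'_L$ for $L\in\mathcal T$. On $K\boxtimes\Gamma=K\boxtimes_SL^2M$, the operator $\phi_\Gamma$ commutes with the right $M$-action. By naturality it also commutes with the left action of $S'\cap M$ on $L^2M$. These two actions generate the commutant of $S$ on $L^2M$. Hence $\phi_\Gamma=t\boxtimes_S1$ for a right $S$-linear operator $t$ on $K$.

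Each $S$–$M$ map $v:L^2M\to H$ gives a bimodule map $1\boxtimes_Sv:\Gamma\to\Gamma\boxtimes H$. The ranges of these maps are total, by Lemma 2.1. Naturality now gives
$$\phi_{\Gamma\boxtimes H}=t\boxtimes_S1_H=\phi_\Gamma\boxtimes1_H.$$
Multiplicativity gives $\phi_{\Gamma\boxtimes H}=(e_\Gamma^*\boxtimes1)(1_\Gamma\boxtimes\phi_H)(e'_\Gamma\boxtimes1)$. So $1_\Gamma\boxtimes\phi_H=1$. Since $M$ is a factor and $\Gamma\neq0$, we get $\phi_H=1$. ∎

For $\mathcal T=\mathcal L$ we can take $S=T_n$. For $\mathcal T=\mathcal R$ we use hyperfiniteness.

**Lemma 6.4.** *For every $H\in\mathcal R$ there is a subalgebra $S=(S'\cap M)'\cap M$ such that $H$ is $S$-trivial and $\Gamma_S\in\mathcal R$.*

*Proof.* We may assume $H\neq0$ and replace $H$ by $\ell^2\otimes H$. Since $T_n$ is a factor, $H$ is then isomorphic to $\ell^2\otimes L^2M$ as a $P_n$–$M$ bimodule, for each $n$. So $H$ is given by a normal homomorphism $\pi:M\to B(\ell^2)\bar\otimes M$ with $\pi|_{P_n}=\operatorname{Ad}w_n$ for unitaries $w_n$. We have $v_n:=w_n^*w_{n+1}\in B(\ell^2)\bar\otimes T_n$.

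*Choice of $S$.* Recursively approximate $v_n$ by a unitary $v_n'\in B(\ell^2)\otimes C_n$. Here $C_n\subset T_n$ is the finite-dimensional algebra of charge-$\mathbb 1$ fields generated by some $A^k$ at finitely many sites beyond $n$. Put $w_n'=v_1'\cdots v_{n-1}'$ and $z_n=w_nw_n'^*$.

As $v_n'\to v_n$ strongly\*, the unitary $z_{n+1}=w_nv_nv_n'^*w_n'^*$ tends to $z_n$. The unitary group is Polish, so we can arrange that $z_n$ converges to a unitary $z$. For $m\ge n$, the map $\operatorname{Ad}z_m^*\circ\pi$ equals $\operatorname{Ad}w_n'$ on $P_n$. Replacing $\pi$ by $\operatorname{Ad}z^*\circ\pi$, we get $\pi|_{P_n}=\operatorname{Ad}w_n'$.

Site $i$ is used only by the $C_n$ with $n<i$. So there are integers $k_i\ge1$ such that the fields $A^\circ$ generated algebraically by $A^{k_i}$ at the sites $i$ contain every $C_n$. Let $A_n^\circ$ be the finite-dimensional part generated by the first $n$ sites. Put $S=A^\circ(\mathbb 1)'\cap M$. As a relative commutant, it satisfies $S=(S'\cap M)'\cap M$.

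*$H$ is $S$-trivial.* Let $s\in S$ and $\xi\in A^\circ(X)$, and take a basis $(b_j)$ in $A^1(X)$. Since $\langle b_j^{(i)}|\xi\rangle\in A^\circ(\mathbb 1)$,
$$[s,\xi]=\sum_j[s,b_j^{(i)}]\,\langle b_j^{(i)}|\xi\rangle.$$
The right side tends to $0$ in $F(X)$ as $i\to\infty$. So $s$ commutes with all of $A^\circ$.

Projecting onto $F_n(X)$ shows that $E_{P_n}(s)$ commutes with $A_n^\circ$. It also commutes with all fields at later sites, so $E_{P_n}(s)\in S$. Thus $\bigcup_n(S\cap P_n)$ is dense in $S$. On this union $\pi(s)=1\otimes s$, since $S$ commutes with every $w_n'$. By normality the same holds on $S$.

*$\Gamma_S$ lies in $\mathcal R$.* Put $\gamma=1\otimes1$. For $a,b\in P_n$,
$$\langle\gamma,a\gamma b\rangle=\tau(E_S(a)b)=\lim_{m\to\infty}\int_{U(A_m^\circ(\mathbb 1))}\langle v,avb\rangle_{L^2M}\,dv.$$
Under (4.2), every such $v$ lies in $\bigoplus_XA_n^\circ(X)\Omega\otimes L^2A_{(n,\infty)}(\bar X)$. So each integral is given by a density matrix supported on the fixed finite-dimensional subspace $\bigoplus_XA_n^\circ(X)\Omega$ of $\bigoplus_XF_n(X)$.

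By compactness, the limit is also given by such a density matrix. Hence $\overline{P_n\gamma P_n}$ is a sum of $F_n(X)$'s. Since $\gamma$ generates $\Gamma_S$, Lemma 6.1 shows that $\Gamma_S$ is $P_n$-trivial. ∎

By Lemmas 6.2–6.4, a bimodule has a half-braiding over $\mathcal L$ exactly when it lies in $\mathcal R$, and vice versa. In both cases the half-braiding is unique, so it is given by $\sigma^{\pm1}$. Every bimodule map is compatible with $\sigma$.

The forgetful functors therefore identify $\mathcal L'=\mathcal R$ and $\mathcal L''=\mathcal R'=\mathcal L$. So $\mathcal L$ is a bicommutant category. By Theorem 4.2,
$$Z(\mathcal L)=\mathcal L\cap\mathcal R\simeq\mathrm{Hilb}(\mathcal B),$$
with braiding $\sigma=F(\beta)$. ∎

## 7. Proof of Theorem C

In this section the factors are arbitrary and all bimodules are bifinite.

**Lemma 7.1.** *An irreducible $M$-bimodule $X$ with $X_\omega\neq0$ is ai.*

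*Proof.* Assume $X\not\cong L^2M$. Let $\mathcal M$ be the II₁ factor of right module endomorphisms of $L^2M\oplus X$, with summand projections $p,q$. The left action embeds $M$ in $\mathcal M$, and $M'\cap\mathcal M=\mathbb Cp+\mathbb Cq$. Put $\mathcal E=M'\cap\mathcal M^\omega$, so that $X_\omega=q\mathcal Ep$.

Let $(a_i)$ be dense in the unit ball of $M$, and put
$$U_k=\{v\in U(\mathcal M):\|[v,a_i]\|_2\le2^{-k}\text{ for }i\le k\}.$$
Let $C_k$ be the $\|\cdot\|_2$-closed convex hull of $\{vpv^*:v\in U_k\}$, and let $y_k$ be its element of least norm. The $C_k$ decrease, so $y_k$ converges to some $y\in\bigcap C_k$. This $y$ commutes with $M$.

For $v\in U_{k+1}$ we have $vy_{k+1}v^*\in C_k$. Hence
$$\|vy_{k+1}v^*-y_k\|_2^2\le\|y_{k+1}\|_2^2-\|y_k\|_2^2\to0.$$
So $y$ commutes with $\mathcal E$. As $q\mathcal Ep\ne0$, it follows that $y=\tau(p)1$.

Let $z=(z_k)$ be self-adjoint and central in $\mathcal E$. Since $y\in C_k$, we can choose $v_k\in U_k$ with $\tau(z_kv_kpv_k^*)\ge\tau(z_ky)-1/k$. This gives $\tau(zp)\ge\tau(z)\tau(p)$, and replacing $z$ by $-z$ gives equality.

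So the center-valued trace of $p$ in $\mathcal E$ is a positive scalar. Comparison yields finitely many $b_i\in q\mathcal Ep$ with $\sum b_ib_i^*=q$. ∎

Thus every $X$ splits as $X^{\rm ai}\oplus X'$, where $X^{\rm ai}$ is ai and $X'_\omega=0$. Since $\bar X_\omega=\overline{X_\omega}$, conjugates of ai bimodules are ai, a point left open in [CJP]. Conjugates of ct bimodules are clearly ct. Expanding in a central basis also shows:
$$\text{if $X$ is ai, then $(X\boxtimes Y)_\omega$ is spanned by }X_\omega\otimes Y_\omega.\tag{7.1}$$

Let $N\subset M$ be irreducible of finite index, with basic construction $M_1$ and basis $(m_k)$ of $M$ over $N$. Put
$$Q={}_NM_N,\qquad\hat Q=M\otimes_NM\cong{}_M(M_1)_M,\qquad D=Q_\omega=N'\cap M^\omega.$$
The algebra $D$ contains $N_\omega$ and $M_\omega$. The space $Q^{\rm ai}$ is closed under products and adjoints, so it is an intermediate subfactor of $N\subset M$. Likewise $M\subset\hat Q^{\rm ai}\subset M_1$.

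The map $m\otimes m'\mapsto(x\mapsto E_N(xm)m')$ identifies $\hat Q^\omega$ with the left $N$-linear maps $M\to M^\omega$. Central elements correspond to maps that are also right $M$-linear. Therefore $d\mapsto\hat d=\sum_km_k\otimes dm_k^*$ is a bijection $D\to\hat Q_\omega$. The summand $M\subset M_1$ accounts exactly for $d\in M_\omega$. So
$$\hat Q^{\rm ai}=M\iff D=M_\omega.\tag{7.2}$$

**Lemma 7.2.** *If $Q$ is ai and $D=M_\omega$, then $\tilde\chi(N)\rightsquigarrow\tilde\chi(M)$.*

*Proof.* Since $N_\omega\subset M_\omega$, the bimodule $Q$ is ct. Let $\mu$ be its multiplication. For $d\in D$ and $m\in M$,
$$\mu u_{Q,Q}(d\otimes m)=md=dm=\mu(d\otimes m).$$
These vectors generate, so $Q$ is a commutative Q-system. Apply (F3). ∎

**Proposition 7.3.** *We have $\tilde\chi(N)\simeq\tilde\chi(M)$ in each of the following cases:*

- *(i) $D=N_\omega=M_\omega$;*
- *(ii) $Q$ and $\hat Q$ are ai, and $D'\cap M=N$.*

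*Proof.* In case (i), $Q$ is ct. For $X\in\tilde\chi(N)$, define $s_X:Q\boxtimes X\to X\boxtimes Q$ by $s_X=u_{X,Q}^*$ in case (i) and $s_X=u_{Q,X}$ in case (ii). We use $\alpha$-induction [LR]:
$$\alpha(X)=X\otimes_NM,\qquad m(x\otimes m')=s_X(m\otimes x)m'.$$
By (F1), $s_X$ carries the usual left action on $M\otimes_NX$ to this left action. Also by (F1), $\alpha$ is a unitary tensor functor, with tensorator $(x\otimes1)\otimes(y\otimes m)\mapsto x\otimes y\otimes m$. In both cases,
$$d(x\otimes1)=x\otimes d\qquad(d\in D,\ x\in X).\tag{7.3}$$
In (i) this holds because $X$ is ct. In (ii) it is (2.2).

*$\alpha$ lands in $\tilde\chi(M)$.* Since $M_\omega\subset D$, equation (7.3) shows that $\alpha(X)$ is ct. Let $b_i\in X_\omega$ be a basis. In case (i), the vectors $b_i\otimes1$ form an $M$-central basis, by (2.2).

In case (ii), consider the $M$–$M^\omega$ bimodular maps
$$t_i:\hat Q^\omega\to(M\otimes_NX\otimes_NM)^\omega,\qquad m\otimes m'\mapsto m\otimes b_i\otimes m'.$$
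They satisfy $\sum t_it_i^*=1$. Applying them to a central basis of $\hat Q^\omega$ shows that $M\otimes_NX\otimes_NM$ is ai. Hence so is its quotient $\alpha(X)$.

*$\alpha$ is braided.* By (7.1), each $\zeta\in\alpha(X)_\omega$ is a sum of terms $b\otimes d$ with $b\in X_\omega$ and $d\in D$. For $y\in Y$, (7.3) identifies $(b\otimes d)\otimes(y\otimes1)$ with $b\otimes y\otimes d$. The map $\alpha(u_{X,Y})$ sends this to $y\otimes b\otimes d$. So it sends $\zeta\otimes(y\otimes1)$ to $(y\otimes1)\otimes\zeta$. These vectors generate, so $\alpha(u_{X,Y})=u_{\alpha(X),\alpha(Y)}$.

*$\alpha$ is fully faithful.* By Frobenius reciprocity, it suffices to show that every $M$-central $\xi\in\alpha(X)$ lies in $X\otimes1$. In case (i) this follows from (7.1) and $D=N_\omega$.

In case (ii), $\xi$ commutes with $M^\omega$. By (7.3), each coefficient $\langle x\otimes1|\xi\rangle\in M$ commutes with $D$. So it lies in $N$, as required.

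*$\alpha$ is essentially surjective.* Let $Y\in\tilde\chi(M)$ be irreducible. It suffices to find a nonzero $N$-sub-bimodule $X\subset Y$ in $\tilde\chi(N)$ such that the map $r:\alpha(X)\to Y$, $x\otimes m\mapsto xm$, is left $M$-linear. Left linearity means $rs_X(m\otimes x)=mx$.

In case (i), take $X=({}_NY_N)^{\rm ai}$. It is ct because $N_\omega=M_\omega$. In an $M$-central basis of $Y^\omega$, an $N$-central element has coefficients in $D=M_\omega$. Hence $X_\omega=Y_\omega\neq0$. For $b\in X_\omega$ we get $rs_X(m\otimes b)=bm=mb$, and the vectors $m\otimes b$ generate.

In case (ii), take $X=\{y\in Y:dy=yd\text{ for all }d\in D\}$. It is ct because $N_\omega\subset D$. Products of central bases of $Y^\omega$ and $Q^\omega$ show that ${}_NY_N$ is ai, and hence so is $X$. We have $rs_X(d\otimes x)=xd=dx$, and the vectors $d\otimes x$ generate.

It remains to prove that $X\ne0$ in case (ii). Consider
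$$u=u_{\hat Q,Y}:M\otimes_NY\to Y\otimes_NM.$$
On both ultrapowers, $d\in D$ acts by left multiplication $1\otimes d$ on the second factor. This action sends $\hat d_1\otimes y$ to $\widehat{dd_1}\otimes y$, and $y\otimes\hat d_1$ to $y\otimes\widehat{dd_1}$. By (2.2), $u$ intertwines the two actions.

For $y\ne0$, the nonzero vector $\zeta=u^*(y\otimes1)$ therefore satisfies $(1\otimes d)\zeta=\zeta d$. Its images under the maps $m\otimes y'\mapsto E_N(m_k^*m)y'$ commute with $D$, and they do not all vanish. ∎

**Lemma 7.4.** *If $Q$ is ai and $N\subset M$ has no proper intermediate subfactor, then $\tilde\chi(N)\rightsquigarrow\tilde\chi(M)$.*

*Proof.* If $D=M_\omega$, use Lemma 7.2. Otherwise $D'\cap M\neq M$, so $D'\cap M=N$. Also $\hat Q^{\rm ai}\ne M$, by (7.2). Intermediate subfactors of $M\subset M_1$ correspond to those of $N\subset M$, so $\hat Q^{\rm ai}=M_1$. Apply Proposition 7.3(ii). ∎

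*Proof of Theorem C.* Choose an irreducible bifinite $N$–$M$ bimodule. By (F2), we may assume that it comes from an irreducible inclusion $N\subset M$. We induct on the integer part of the index.

Suppose first that $D=M_\omega$, which covers index $1$. Put $N_0=Q^{\rm ai}$. Then $D\subset N_0^\omega$, so
$$D=M_\omega\subset(N_0)_\omega\subset N_0'\cap M^\omega\subset D.$$
All these algebras are therefore equal. Lemma 7.2 applies to $N\subset N_0$, and Proposition 7.3(i) applies to $N_0\subset M$. Hence $\tilde\chi(N)\rightsquigarrow\tilde\chi(M)$.

Now suppose that $D\ne M_\omega$. By (7.2), we can choose a minimal intermediate subfactor $M\subsetneq P\subset\hat Q^{\rm ai}$. Lemma 7.4 gives $\tilde\chi(M)\rightsquigarrow\tilde\chi(P)$.

The inclusion $P\subset M_1$ is irreducible of index at most $[M:N]/2$. By induction, $\tilde\chi(P)$ and $\tilde\chi(M_1)$ have a common condensation. Finally $\tilde\chi(M_1)\simeq\tilde\chi(N)$, by (F2). ∎

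*Proof of Corollary D.*

(1) Apply Theorem A to the pointed UBTC determined by the quadratic form. Its simple objects give bimodules of left and right dimension one, by Lemma 3.1. Such bimodules and their self-braidings recover $(\chi(M),\kappa)$ [CJP].

(2) We use two standard facts [DMNO]. Condensation preserves modularity. A unitary modular category condenses to $\mathrm{Vec}$ exactly when it is the center of a unitary fusion category, and this holds for every $\mathcal D\boxtimes\mathcal D^{\rm rev}$ with $\mathcal D$ unitary modular.

If $\mathcal B_1,\mathcal B_2$ come from commensurable factors, Theorem C gives
$$\mathcal B_1\boxtimes\mathcal B_2^{\rm rev}\rightsquigarrow\mathcal D\boxtimes\mathcal D^{\rm rev}\rightsquigarrow\mathrm{Vec}.$$
Conversely, if they are unitarily Witt equivalent, then $\mathcal B_1\boxtimes\mathcal B_2^{\rm rev}\boxtimes\mathcal B_2$ condenses to both. Realize this product as $\tilde\chi(N)$ by Theorem A. The two Q-systems define finite-index extensions of $N$ [CHJP], whose invariants are $\mathcal B_1$ and $\mathcal B_2$ by (F3).

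(3) The factor $M^{\rm op}$ is isomorphic to the complex conjugate of $M$. So its invariant has the conjugate Gauss sum. The phase of the Gauss sum is a Witt invariant [DMNO], and (2) applies. ∎
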